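\documentclass[a4paper]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Calder\'on projection beyond ellipticity]
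{The Calder\'on Projection beyond Ellipticity:\\
A \v Sapiro--Lopatinski\u\i\ Theorem for\\ Maximally Hypoelliptic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a system of any order built from H\"ormander vector fields on a compact manifold with non-characteristic boundary, and impose differential boundary conditions. We prove that the problem has maximal regularity if and only if $A$ satisfies the maximal estimate in the interior and certain model problems on the half-line have no rapidly decreasing solution. The models are indexed by irreducible representations of a nilpotent group. This is the counterpart, for boundary problems, of the Helffer--Nourrigat conjecture, and no constant rank condition is assumed. We apply the theorem to construct a canonical Calder\'on projection for maximally hypoelliptic operators, to obtain maximally regular selfadjoint extensions, and to prove continuous dependence on the coefficients.
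\end{abstract}

\maketitle

\section{Introduction}

We study boundary value problems for operators which are controlled by a family of H\"ormander vector fields and need not be elliptic. We (i) find a necessary and sufficient condition for such a problem to have optimal regularity; (ii) construct a canonical Calder\'on projection in this setting; and (iii) show that it is Lagrangian for symmetric operators and varies continuously with the coefficients.

\subsection{The elliptic picture}
The theory of an elliptic operator $A$ on a compact manifold $M$ with boundary $\Sigma$ rests on the following properties.

\begin{description}
\item[SL] A boundary condition is regular exactly when certain ordinary differential equations on the half-line, one for each nonzero covector of $\Sigma$, have no decaying solution \cite{ADN,Hor}.
\item[InvDoub] $A$ and its formal adjoint $A^t$ can be combined in a problem which is invertible modulo solutions with zero Cauchy data. The inverse yields a projection $C_+$ onto the Cauchy data of $\ker A$.
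\item[Cob] If $A=A^t$, the Cauchy data space is Lagrangian and $A$ has a regular selfadjoint Fredholm extension.
\item[Param] Under weak inner unique continuation, $C_+$ depends continuously on $A$.
\end{description}

The last three labels are those of Boo{\ss}-Bavnbek, Lesch and Zhu \cite{BLZ}, who studied these properties for general elliptic operators of first order. Their construction uses (SL) and the sectorial projections of the tangential operator. For later developments in the elliptic case see \cite{BB,BDZZ}. In \cite[Section 1.2]{BLZ} they express the hope for a similar theory of hypoelliptic and subelliptic operators. That is the problem treated here.

\subsection{Beyond ellipticity}
A polynomial $A$ of degree $m$ in H\"ormander fields $X_j$ is \emph{maximally hypoelliptic} if $Au$ and $u$ control all products of $m$ fields applied to $u$, locally in $L^2$. In the interior this property is understood. Helffer and Nourrigat characterized it on graded groups by injectivity in irreducible representations \cite{HN79}, and conjectured a criterion for arbitrary H\"ormander fields \cite{HN85}. The conjecture was proved by Androulidakis, Mohsen and Yuncken \cite{AMY}.

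\subsubsection*{Property \textup{(SL)}}
At a boundary, the results known to us concern particular boundary conditions or conditions arising from positive quadratic forms. They include the regularity theorems of Kohn and Nirenberg \cite{KN}, the Dirichlet problem for sums of squares and for the Kohn Laplacian \cite{Der,Jer}, and the Neumann problem on Carnot groups \cite{Nhi}. The closest work is that of Street \cite{Str25}, who develops function spaces, trace theorems and estimates for quadratic forms in the general non-characteristic setting. We know of no earlier necessary and sufficient condition for general boundary operators. Theorem \ref{t:main} gives one, for systems of any order, possibly overdetermined.

\subsubsection*{Properties \textup{(InvDoub), (Cob), (Param)}}
The tangential operator is of no use here. For the fields $\partial_t$ and $\partial_y+t\partial_z$ on $\{t\ge0\}$, setting $t=0$ removes the direction $z$ altogether. We shall nevertheless obtain all three properties, in every order, as consequences of (SL); see Theorem \ref{t:calderon}.

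We do not treat characteristic boundary points or fields of unequal weights, and we do not address unique continuation. Nor do we claim that $C_+$ belongs to a pseudodifferential calculus.

\subsection{The present approach}
No parametrix is constructed. Suppose that the estimate fails along a sequence of functions. Their energy may be spread over more and more frequency scales, so that blowing up at a single scale gives no solution of finite energy. We therefore blow up at all dyadic scales at once. The limit is a unitary representation of a nilpotent group in which dilation is implemented by a unitary shift. Because of this symmetry, a sum over all scales on one spectral shell of a central element equals a sum over all shells at one scale. The latter is finite, and this identity, \eqref{e:transport}, produces a model solution of finite energy.

Several ingredients have known antecedents. Estimates by blow-up and contradiction are familiar from \cite{Sim}. Our limit is a relative of microlocal defect measures \cite{Ger,FF}. Induction over central quotients goes back to \cite{HN79}. The representations which index the models are those of \cite{HN85,AMY}, taken on the boundary.

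Section \ref{s:setup} states the main result. Section \ref{s:models} transfers estimates from the manifold to the models, Section \ref{s:limit} carries out the blow-up, and Section \ref{s:proof} completes the proof. Section \ref{s:calderon} contains the applications.

\section{H\"ormander fields on manifolds with boundary}\label{s:setup}

\subsection{The general set-up}
Let $\widetilde M$ be a closed manifold and $t$ a smooth function with $dt\ne0$ on $\Sigma=\{t=0\}$. Put $M=\{t\ge0\}$. Let $X_0,\dots,X_r$ be real vector fields whose commutators of length at most $\kappa$ span $T\widetilde M$. We assume
\begin{equation}\label{e:nc}
X_0t=1,\qquad X_1t=\dots=X_rt=0\qquad\text{near }\Sigma .
\end{equation}
This is just a normal form for a \emph{non-characteristic} boundary. Indeed, if at each point of $\Sigma$ one of the given fields is transversal, then some combination $X_0$ of them satisfies $X_0t=1$ near $\Sigma$, and we may replace $X_j$ by $X_j-(X_jt)X_0$. The flow of $X_0$ gives a collar in which $X_0=\partial_t$. We fix a density which is a product there, and write $\gamma$ for restriction to $\Sigma$.

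For a word $I=(i_1,\dots,i_p)$ put $X_I=X_{i_1}\cdots X_{i_p}$ and $|I|=p$. An operator has \emph{order at most $p$} if it is a combination of the $X_I$, $|I|\le p$, with smooth coefficients. Let
\[
\Lambda=\Bigl(1+\sum X_j^tX_j\Bigr)^{1/2},
\]
and let $H^k$, $k\in\Z$, be the Hilbert scale with norms $\|u\|_k=\|\Lambda^ku\|$. We use the following results of Rothschild and Stein \cite{RS}. For $k\ge0$, the space $H^k$ consists of those $u$ for which the right side of
\begin{equation}\label{e:RS}
\|u\|_k\asymp\sum_{|I|\le k}\|X_Iu\|
\end{equation}
is finite, and the norms are equivalent. Moreover $H^1$ embeds in the ordinary Sobolev space of order $1/\kappa$. By duality, operators of order $p$ map $H^{k+p}$ to $H^k$ for all $k\in\Z$.

Two elementary facts involve only differentiation in $t$. The first is
\begin{equation}\label{e:trace}
\|\gamma u\|^2\le C\|u\|\,\|u\|_1 .
\end{equation}
The second is the following.
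\begin{equation}\label{e:hardy}
\parbox{0.84\textwidth}{An element of $H^m$ which vanishes on one side of $\{t=0\}$ is a limit in $H^m$ of smooth elements supported in the other, open, side.}
\end{equation}
To see this, cut off at distance $\delta$ from $\{t=0\}$. The commutator terms are of size $\delta^{-j}X_Ju$ on $\{|t|\le2\delta\}$, with $|J|\le m-j$. They tend to zero by Taylor's formula, because $\partial_t^jX_Ju\in L^2$.

We let $H^k(M)$ be the space of restrictions of $H^k$ to $M$, and for $k\ge1$ we put $H^{k-1/2}(\Sigma)=\gamma H^k$. Both carry quotient norms. The closure of $C_0^\infty(M\setminus\Sigma)$ in $H^k(M)$ is $H^k_0(M)$.

Our data are a system and finitely many boundary operators (possibly none),
\[
A=\sum_{|I|\le m}a_IX_I,\qquad B_\nu=\sum_{|I|\le m_\nu}b_{\nu,I}X_I,\qquad 0\le m_\nu<m .
\]
The coefficients are smooth rectangular matrices, and fibre dimensions are suppressed from the notation. Sections of a subbundle, given by a projection $p$, are covered by appending the operators $X_I(1-p)$, $|I|=m$, to $A$. We consider the interior estimate
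\begin{equation}\tag{I}\label{e:I}
\|u\|_m\le C\bigl(\|Au\|+\|u\|\bigr),\qquad u\in C_0^\infty(M\setminus\Sigma),
\end{equation}
and the estimate up to the boundary, for $u\in H^m(M)$,
\begin{equation}\tag{E}\label{e:E}
\|u\|_{H^m(M)}\le C\Bigl(\|Au\|_{L^2(M)}+\sum_\nu\|\gamma B_\nu u\|_{H^{m-m_\nu-1/2}(\Sigma)}+\|u\|_{L^2(M)}\Bigr).
\end{equation}
Condition \eqref{e:I} plays the role of ellipticity. It holds if $A$ is maximally hypoelliptic near $M$. Apply it to $e^{i\lambda t}\psi$, with $\psi$ supported in the collar, and let $\lambda\to\infty$. This shows that the coefficient $a_0$ of $X_0^m$ is injective at each point of $\Sigma$.

\subsection{The model problems}
Let $\fg$ be the free nilpotent Lie algebra of step $\kappa$ with generators $e_0,\dots,e_r$, and let $\delta_\eps$ be its dilations. Let $\fn$ be the ideal spanned by $e_1,\dots,e_r$ and all commutators. Write $\fn_d$ for the part of $\fn$ of degree at least $d$, so that
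\[
\fn_1=\fn,\qquad \fn_{\kappa+1}=0,\qquad [\fg,\fn_d]\subset\fn_{d+1}.
\]
We identify the groups $G$, $N$ with $\fg$, $\fn$ by the exponential map. Fix a homogeneous basis $(b_i)$ of $\fg$ consisting of $e_0$ and a basis of $\fn$.

Let $\beta$ be the linear map which sends a commutator of the $e_j$ of length at most $\kappa$ to the same commutator of the $X_j$. Put $\beta_\eps=\beta\circ\delta_\eps$ and
\[
T_\eps(v)=\exp\bigl(\beta_\eps v+\tfrac12\operatorname{div}\beta_\eps v\bigr),\qquad v\in\fg .
\]
This is a unitary operator on $L^2(\widetilde M)$. By \eqref{e:nc} the fields $\beta(\fn)$ are tangent to $\Sigma$ and span $T\Sigma$. For $v\in\fn$ we thus obtain unitaries $T^\Sigma_\eps(v)$ on $L^2(\Sigma)$ with $\gamma T_\eps(v)=T_\eps^\Sigma(v)\gamma$. For $f\in C_0^\infty(N)$ put $T^\Sigma_\eps(f)=\int f(v)T^\Sigma_\eps(v)\,dv$.

\begin{dfn}\label{d:cone}
The \emph{boundary cone} $\Gamma$ consists of the pairs $(x,\pi)$, where $x\in\Sigma$ and $\pi$ is a nontrivial irreducible unitary representation of $N$, such that
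\begin{equation}\label{e:cone}
|c(x)|\,\|\pi(f)\|\le\limsup_{\eps\to0}\|c\,T^\Sigma_\eps(f)\|\qquad\text{for all }c\in C(\Sigma),\ f\in C_0^\infty(N).
\end{equation}
\end{dfn}

Clearly $\Gamma$ is invariant under $\pi\mapsto\pi\circ\delta_\lambda$.

\begin{remark}
The cone has an explicit description, which we quote but shall not use. Consider all limits in $\fn^*$ of functionals $v\mapsto\eta_n(\beta_{\eps_n}v)$, where $\eta_n\in T^*_{y_n}\Sigma$, $y_n\to x$ and $\eps_n\to0$. They form the Helffer--Nourrigat cone of the weighted fields $\beta(b_i)|_\Sigma$ at $x$. By \cite{AMY}, \eqref{e:cone} holds exactly when the Kirillov orbit of $\pi$ lies in this cone. In the elliptic case this gives the nonzero covectors of $\Sigma$. In the equiregular case it gives all nontrivial irreducible representations of the osculating group of $\Sigma$.
\end{remark}

Let $\pi$ act on $V_\pi$, with smooth vectors $V_\pi^\infty$. The induced representation of $G$ acts on $L^2(\R;V_\pi)$, with generators
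\begin{equation}\label{e:induced}
X_0^\pi=\partial_t,\qquad X_j^\pi=d\pi\bigl(e^{t\ad e_0}e_j\bigr)\quad(j\ge1).
\end{equation}
In any unitary representation of $G$ we write $X_j$ for the action of $e_j$. Then $\Delta=-\sum X_j^2$ is essentially selfadjoint on the smooth vectors, and
\begin{equation}\label{e:folland}
\|\Delta^{k/2}\psi\|\asymp\sum_{|I|=k}\|X_I\psi\|,\qquad k\ge0;
\end{equation}
see \cite{Fol,tER}. With $\Lambda=(1+\Delta)^{1/2}$ we get a scale $H^k_\pi$ on $L^2(\R;V_\pi)$, for which \eqref{e:RS}--\eqref{e:hardy} hold.

The \emph{depth} of $\pi$ is the largest $d$ with $d\pi(\fn_d)\neq0$. By Schur's lemma some $b_i$ of degree $d$ acts as a nonzero scalar, also in the induced representation. Hence \eqref{e:folland} gives a spectral gap:
\begin{equation}\label{e:gap}
\Delta\ge c_\pi>0\qquad\text{on }L^2(\R;V_\pi).
\end{equation}

\begin{dfn}
Put $A_{x,\pi}=\sum_{|I|=m}a_I(x)X_I^\pi$ and $B_{\nu,x,\pi}=\sum_{|I|=m_\nu}b_{\nu,I}(x)X^\pi_I$. The \emph{model problem} at $(x,\pi)$ is
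\begin{equation}\label{e:model}
A_{x,\pi}v=0\quad\text{for }t>0,\qquad (B_{\nu,x,\pi}v)(0)=0\quad\text{for all }\nu .
\end{equation}
A solution is \emph{rapidly decreasing} if it lies in the Schwartz space $\cS([0,\infty);V^\infty_\pi)$. It has \emph{finite energy} if it is the restriction of an element of $H^m_\pi$.
\end{dfn}

\subsection{The main result}

\begin{theorem}\label{t:main}
The following are equivalent.
\begin{enumerate}
\item[(a)] The estimate \eqref{e:E} holds.
\item[(b)] The estimate \eqref{e:I} holds, and for no $(x,\pi)\in\Gamma$ does \eqref{e:model} have a nonzero rapidly decreasing solution.
\item[(c)] The estimate \eqref{e:I} holds, and for no $(x,\pi)\in\Gamma$ does \eqref{e:model} have a nonzero solution of finite energy.
\end{enumerate}
If they hold, the problem is regular: whenever $u,Au\in L^2(M)$ and $\gamma B_\nu u\in H^{m-m_\nu-1/2}(\Sigma)$ for all $\nu$, we have $u\in H^m(M)$. If $Au$ and the $\gamma B_\nu u$ are smooth, then $u\in C^\infty(M)$.
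\end{theorem}

\begin{example}
On $[0,1]\times\mathbb T^2$ take $X_0=\partial_t$, $X_1=\partial_y+t\partial_z$ and $A=-X_0^2-X_1^2$. Impose the Dirichlet condition at $t=1$, and $B=X_0-iaX_1$ at $t=0$, with $a\in\mathbb C$. Here $N=\R^2$, and all characters $(\xi,\lambda)\neq0$ belong to $\Gamma$. The model at $t=0$ is
\[
-v''+(\xi+\lambda t)^2v=0,\qquad v'(0)+a\xi v(0)=0 .
\]
Let $h(\xi,\lambda)=-v'(0)/v(0)>0$ for the decaying solution of the equation. It is continuous, homogeneous under the dilations, and even. Hence $h/|\xi|$ has range $[a_*,\infty)$ for some $a_*>0$. The function $h(\xi,-1)$ satisfies $h'=\xi^2-h^2$, so it cannot stay above $\xi$ for all $\xi>0$. Thus $a_*<1$. By the theorem, \eqref{e:E} holds if and only if
\[
a\notin(-\infty,-a_*]\cup[a_*,\infty).
\]
For the Laplacian in two variables only $a=\pm1$ would be excluded.
\end{example}

\section{From the manifold to the models}\label{s:models}

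\subsection{Approximate representations}
Since the $\beta(b_i)$ span the tangent space, a vector field which is $O(\eps^{\kappa+1})$ in $C^\infty$ can be written as
\begin{equation}\label{e:span}
\eps\sum c_i\,\beta_\eps(b_i),\qquad c_i=O(1)\text{ in }C^\infty .
\end{equation}
The same holds on $\Sigma$ with $b_i\in\fn$.

\begin{lemma}\label{l:approx}
\textup{(a)} Locally uniformly in $v,v'\in G$,
\[
\bigl\|\bigl(T_\eps(v)T_\eps(v')-T_\eps(vv')\bigr)u\bigr\|\le C\eps\Bigl(\|u\|+\sum\|\beta_\eps(b_i)u\|\Bigr).
\]
Moreover $T_\eps(v)^{-1}\beta_\eps(b_j)T_\eps(v)=c+\sum c_i\beta_\eps(b_i)$, with coefficients bounded in $C^\infty$. The same is true on $\Sigma$ for $v,v'\in N$.

\textup{(b)} Let $D$ be a monomial in the $b_i\in\fn$, and let $D_\eps$ be the same monomial in the $\beta_\eps(b_i)|_\Sigma$. Define $Df$ by $\pi(Df)=d\pi(D)\pi(f)$ for all $\pi$. Then
\[
\|D_\eps T^\Sigma_\eps(f)-T^\Sigma_\eps(Df)\|=O(\eps).
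\]
\end{lemma}

\begin{proof}
(a) The map $\beta_\eps$ is $O(\eps)$ and preserves brackets modulo $O(\eps^{\kappa+1})$. By Taylor expansion in $\eps$ and the Campbell--Hausdorff formula, the flows underlying $T_\eps(v)T_\eps(v')$ and $T_\eps(vv')$ differ by a diffeomorphism $\mathrm{id}+O(\eps^{\kappa+1})$. Likewise, conjugation by the flow of $\beta_\eps v$ acts on $\beta_\eps(\fg)$ as the adjoint action, modulo $O(\eps^{\kappa+1})$. Now use \eqref{e:span}.

(b) Consider the operators
\[
K_\eps(a)g(y)=\int a(v,y,\eps)\,g\bigl(\exp(\beta_\eps v)y\bigr)\,dv,
\]
with $a$ smooth and compactly supported in $v$. They are uniformly bounded on $L^2(\Sigma)$ and include $T^\Sigma_\eps(f)$. The formula for the derivative of the exponential and \eqref{e:span} give
\[
\partial_{v_i}\bigl(g\circ\exp\beta_\eps v\bigr)=\sum_l M_{il}(v,y,\eps)\,\beta_\eps(b_l)\bigl(g\circ\exp\beta_\eps v\bigr).
\]
Here $M$ is smooth, and $M(v,y,0)$ is the invertible matrix which occurs in the same formula on $N$. Invert $M$ and integrate by parts in $v$. We get $\beta_\eps(b_l)K_\eps(a)=K_\eps(a')$, where $a'=b_la$ at $\eps=0$. Iterate.
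\end{proof}

\subsection{Transplanting estimates}

\begin{prop}\label{p:transplant}
Let $(x,\pi)\in\Gamma$.

\textup{(a)} If \eqref{e:I} holds, then $\|v\|_m\le C_\pi\|A_{x,\pi}v\|$ for all $v\in H^m_\pi$ which vanish for $t<0$.

\textup{(b)} If \eqref{e:E} holds, then \eqref{e:model} has no nonzero rapidly decreasing solution.
\end{prop}

\begin{proof}
By Lemma \ref{l:approx}, the map $c\otimes f\mapsto(cT^\Sigma_\eps(f))_\eps$ is a $*$-homomorphism from $C(\Sigma)\otimes C^*(N)$ to the algebra of bounded operator families modulo those tending to zero in norm. The spectrum of $C(\Sigma)\otimes C^*(N)$ carries the product topology. So \eqref{e:cone} says that the representation $(x,\pi)$ vanishes on the kernel of this homomorphism.

Fix a unit vector $\xi\in V_\pi$. It defines a pure state of the image. A set of states which detects positivity has every pure state in its weak$^*$ closure \cite[3.4.1]{Dix}. Hence there are $\eps_n\to0$ and unit vectors $g_n\in L^2(\Sigma)$ such that
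\[
\scalar{c\,T^\Sigma_{\eps_n}(f)g_n}{g_n}\longrightarrow c(x)\scalar{\pi(f)\xi}{\xi}\qquad\text{for all }c,f .
\]

Let $v=\sum_i\varphi_i(t)\pi(f_i)\xi$ be a finite sum with $\varphi_i\in C_0^\infty(\R)$. Such functions are dense in $\cS(\R;V_\pi^\infty)$ and in $H^m_\pi$. Writing $\eps=\eps_n$, put
\[
u_n=\eps^{-1/2}\sum_i\varphi_i(t/\eps)\,T_\eps^\Sigma(f_i)g_n .
\]
By Taylor's formula in $t$, on the slice $t=\eps s$ we have
\[
\eps X_j=\beta_\eps\bigl(e^{s\ad e_0}e_j\bigr)\big|_\Sigma+O(\eps^{\kappa+1}),\qquad j\ge1 .
\]
By \eqref{e:span} and Lemma \ref{l:approx}(b), it follows that $\eps^p\|Du_n\|\to\|D_{x,\pi}v\|$ for each operator $D$ of order at most $p$. Here $D_{x,\pi}$ is formed from the terms of order $p$. The norms may be taken over $\{t>0\}$ or over the whole line.

(a) Take the $\varphi_i$ supported in $(0,\infty)$ and apply \eqref{e:I} to $\eps^mu_n$. In the limit, $\|\Delta^{m/2}v\|\le C\|A_{x,\pi}v\|$. Conclude by \eqref{e:hardy} and \eqref{e:gap}.

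(b) Fix $\chi\in C_0^\infty(\R)$ with $\chi(0)=1$. Bound the norm of $\gamma B_\nu u_n$ by that of its extension $\chi(t/\eps)\gamma B_\nu u_n$, to which the same computation applies. Then \eqref{e:E} gives
\[
\sum_{|I|=m}\|X_I^\pi v\|_{L^2(\R_+)}\le C\Bigl(\|A_{x,\pi}v\|_{L^2(\R_+)}+\sum_\nu\bigl\|\chi\cdot(B_{\nu,x,\pi}v)(0)\bigr\|_{m-m_\nu}\Bigr).
\]
By density this holds for all Schwartz functions $v$. A rapidly decreasing solution therefore satisfies $\partial_t^mv=0$ for $t>0$, and so it vanishes.
\end{proof}

\section{Blowing up at all scales}\label{s:limit}

\subsection{A transmission estimate}
We treat two settings simultaneously.
\begin{description}
\item[Manifold] $L=L^2(\widetilde M)$, with the operators introduced above, and $\Gamma'=\Gamma$.
\item[Model] A pair $(x,\pi)\in\Gamma$ is fixed and $L=L^2(\R;V_\pi)$. The symbols $X_j,A,B_\nu,H^k$ denote the model objects, and all coefficients are constant. We let $T_\eps(v)$ be the induced representation at $\delta_\eps v$, and $T^\Sigma_\eps=\pi\circ\delta_\eps$. The set $\Gamma'$ consists of those $(x,\pi')\in\Gamma$ for which $\pi'$ has smaller depth than $\pi$.
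\end{description}
Consider the equations
\begin{equation}\label{e:transm}
Au=F\ \text{ on }\{t>0\},\qquad
\Lambda^{2m}u=\sum_{|I|\le m}X_IF_I\ \text{ on }\{t<0\},\qquad
\gamma B_\nu u=\gamma v_\nu .
\end{equation}
The second equation serves only to control the extension of $u$ to $\{t<0\}$.

\begin{prop}\label{p:core}
Assume \eqref{e:I}, and assume that for no pair in $\Gamma'$ does the model problem have a nonzero solution of finite energy. Then, in either setting, all solutions $u\in H^m$ of \eqref{e:transm} satisfy
\begin{equation}\label{e:core}
\|u\|_m\le C\Bigl(\|F\|+\sum\|F_I\|+\sum\|v_\nu\|_{m-m_\nu}+\|u\|_{m-1}\Bigr).
\end{equation}
\end{prop}

The proof occupies the rest of this section. Suppose that there are solutions $u_n$ with $\|u_n\|_m=1$ for which the bracket in \eqref{e:core} tends to zero.

\subsection{The limit space}
Fix a free ultrafilter $\omega$ on the integers $n\ge0$, and put $\eps_k=2^{-k}$ for $k\ge0$. Call a family $\psi=(\psi_{n,k})$ in $L$ \emph{admissible} if
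\[
\sup_n\sum_k\|(\eps_k\Lambda)^j\psi_{n,k}\|^2<\infty\quad\text{for all }j\ge0,
\qquad \lim_\omega\|\psi_{n,k}\|=0\quad\text{for each }k .
\]
Put
\[
\scalar{\psi}{\psi'}=\lim_\omega\sum_k\scalar{\psi_{n,k}}{\psi'_{n,k}} .
\]
Let $\cD$ be the space of admissible families modulo null families, and let $\cH$ be its completion. The second condition ensures that multiplication by $\eps_k$ annihilates $\cD$.

The following operations preserve admissibility, by \eqref{e:RS} and Lemma \ref{l:approx}(a). They also preserve null families, by interpolation.
\begin{enumerate}
\item Application of $\eps_k^pD$, where $D$ has order at most $p$. We denote the resulting operator by $D$ again. Only the terms of order $p$ survive, and the coefficients commute with the $X_j$ in the limit.
\item Application of $T_{\eps_k}(v)$. By Lemma \ref{l:approx}(a) this defines a unitary representation $\rho$ of $G$. The elements of $\cD$ are smooth vectors, and $d\rho(e_j)=X_j$.
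\item Application of $\varphi(\eps_k\Lambda)$, $\varphi\in C_0^\infty(\R)$. This is the functional calculus of a selfadjoint operator $\Lambda_\infty\ge0$, and $\cD$ is a core for all its powers. On $\cD$ we have $\Lambda_\infty^2=\Delta$. Hence $\Lambda_\infty=\Delta^{1/2}$, and $\cD$ is dense in the space $\cH^\infty$ of smooth vectors of $\rho$.
\item Multiplication by $\chi(t/\eps_k)$, where $\chi$ is smooth and constant near $\pm\infty$. We write $\chi(s)$ for this operator. It extends to a representation of $C([-\infty,\infty])$.
\item The shift $(S\psi)_{n,k}=\psi_{n,k+1}$, which is unitary on $\cH$.
\end{enumerate}
If $v_0$ denotes the $e_0$-component of $v$, then by \eqref{e:nc} and the definition of $S$,
\begin{equation}\label{e:cov}
\rho(v)\chi(s)\rho(v)^{-1}=\chi(s+v_0),\qquad S^{-1}\rho(v)S=\rho(\delta_2v),\qquad S\chi(s)S^{-1}=\chi(2s).
\end{equation}
Let $P_+$, $P_-$ and $P$ be the spectral projections of $s$ for $\{+\infty\}$, $\{-\infty\}$ and $\R$. They commute with $\rho$, with $S$ and with the coefficients.

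By Mackey's imprimitivity theorem, $P\cH=L^2(\R;\cK)$, and $\rho$ is induced there from a representation $\rho_0$ of $N$ on $\cK$. Thus it has the form \eqref{e:induced} in the variable $s$. A coefficient $c$ acts on $P\cH$ through $c|_\Sigma$ and commutes with $\rho$ and $s$. So $C(\Sigma)$ acts on $\cK$ and commutes with $\rho_0$. For $\psi\in\cH^\infty$ we write $\psi(0)$ for the value of $P\psi$ at $s=0$.

\begin{lemma}\label{l:boundary}
For $\psi,\psi'\in\cD$,
\begin{equation}\label{e:limtrace}
\scalar{\psi(0)}{\psi'(0)}_{\cK}=\lim_\omega\sum_k\eps_k\scalar{\gamma\psi_{n,k}}{\gamma\psi'_{n,k}} .
\end{equation}
Every nontrivial irreducible pair $(x',\pi')$ which is weakly contained in $\cK$ belongs to $\Gamma'$.
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(\R)$ real with $\int\chi^2=1$. Both sides of \eqref{e:limtrace} equal
\[
\lim_{\delta\to0}\delta^{-1}\scalar{\chi(s/\delta)\psi}{\chi(s/\delta)\psi'} .
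\]
For the right side this uses the uniform bound on $\eps_k\partial_t\psi_{n,k}$. Since $\gamma T_\eps(v)=T^\Sigma_\eps(v)\gamma$ for $v\in N$, and since the vectors $\psi(0)$ are dense in $\cK$, we obtain
\[
\|c\,\rho_0(f)\|\le\limsup_{\eps\to0}\|c\,T^\Sigma_\eps(f)\| .
\]
In the manifold setting this proves the claim. In the model setting it shows that $(x,\pi')\in\Gamma$, because $\Gamma$ is dilation invariant. Moreover, if $\pi$ has depth $d$, then $\fn_d$ acts by scalars in $\pi$. These become zero after rescaling, so $\pi'$ has smaller depth.
\end{proof}

\subsection{The limit equations}
Choose $0\le\varphi\in C_0^\infty(\frac12,2)$ such that the functions $\varphi_l(\lambda)=\varphi(2^{-l}\lambda)$, $l\in\Z$, sum to $1$ for $\lambda>0$. Define
\[
u^{(l)}=\bigl(\eps_k^{-m}\varphi_l(\eps_k\Lambda)u_n\bigr)_{n,k}\in\cD .
\]
These families are admissible because $\|u_n\|_m=1$ and $\|u_n\|_{m-1}\to0$. Since $\Lambda\ge1$, we have $\|u^{(0)}\|\ge c>0$. Furthermore
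\begin{equation}\label{e:shift}
u^{(l)}=2^{-lm}S^lu^{(0)},\qquad \varphi_j(\Lambda_\infty)\sum_lu^{(l)}=u^{(j)} .
\end{equation}
In the second formula at most three terms contribute. We shall reach a contradiction by showing that $u^{(0)}=0$.

\begin{lemma}\label{l:equations}
Let $\psi\in\cH^\infty$, and let $\chi_\pm$ be as in \textup{(4)}, supported in $\{\pm s>0\}$. Let $D$ be a monomial in the $b_i$ of degree $p\ge m$. Then
\begin{align}
\sum_l\scalar{Au^{(l)}}{D\chi_+(s)\psi}&=0,\label{e:plus}\\
\sum_l\scalar{\Delta^mu^{(l)}}{\chi_-(s)\psi}&=0.\label{e:minus}
\end{align}
If all factors of $D$ lie in $\fn$, then also
\begin{equation}\label{e:bdry}
\sum_l\scalar{(B_\nu u^{(l)})(0)}{(D\psi)(0)}=0 .
\end{equation}
The series converge absolutely.
\end{lemma}

\begin{proof}
Let $w\in H^a$, let $D'$ have order at most $q$, where $q>a$, and let $\psi$ be admissible. We claim that
\begin{equation}\label{e:pair}
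\sum_k\bigl|\scalar{\eps_k^{-a}\varphi_l(\eps_k\Lambda)w}{\eps_k^qD'\psi_{n,k}}\bigr|\le C_\psi2^{-|l|}\|w\|_a
\end{equation}
uniformly in $n$. The first entries have $\ell^2$-norm in $k$ at most $C2^{-la}\|w\|_a$, and are spectrally supported where $\eps_k\Lambda\asymp2^l$. The corresponding spectral parts of the second entries have $\ell^2$-norm $O(2^{lq})$ for $l<0$, because $D'$ maps $L$ to $H^{-q}$. For $l\ge0$ this norm is $O(2^{-lj})$ for every $j$. This proves \eqref{e:pair}.

By \eqref{e:pair} with $w=u_n$, $a=m$ and $D'=A^tD$, we may interchange $\sum_l$ and $\lim_\omega$ in \eqref{e:plus}. Its left side is then
\[
\lim_\omega\sum_k\scalar{Au_n}{\eps_k^pD\chi_+(t/\eps_k)\psi_{n,k}} .
\]
The test functions are supported in $\{t>0\}$, so $Au_n$ may be replaced by its datum $F$. The limit vanishes, by \eqref{e:pair} with $w=F$ and $a=0$. Equation \eqref{e:minus} follows in the same way. Here the datum $\sum X_IF_I$ tends to zero in $H^{-m}$, and we use $a=-m$, $q=0$.

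For \eqref{e:bdry} put $a=m-m_\nu\ge1$. By \eqref{e:limtrace} the $l$-th term is the limit of
\[
\sum_k\eps_k^{1-a}\scalar{\gamma B_\nu\varphi_l(\eps_k\Lambda)u_n}{\eps_k^p\gamma D\psi_{n,k}} .
\]
For $l\ge0$ this is $O(2^{l(1/2-a)})$ by \eqref{e:trace}. For $l<0$ we first move the tangential operator $D$ to the left, and get $O(2^{l(p+1/2-a)})$. So we may again sum in $l$ before taking the limit, and then replace $\gamma B_\nu u_n$ by $\gamma v_\nu$. The same bounds show that the result is $O(\|v_\nu\|_a)$, which tends to zero.

This proves the three identities for $\psi\in\cD$. The same estimates in $\cH$ show that the series are continuous in $\psi\in\cH^\infty$.
\end{proof}

\subsection{Far from the boundary}
On $P_\pm\cH$ we may take $\chi_\pm(s)=1$. Insert $\psi=\Lambda_\infty^{-2m}\varphi(\Lambda_\infty)P_-\xi$ in \eqref{e:minus}, with $\xi\in\cH$ arbitrary. By \eqref{e:shift} this gives $P_-u^{(0)}=0$.

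Next apply \eqref{e:I}, or Proposition \ref{p:transplant}(a) in the model setting, to the functions $\chi_+(t/\eps_k)\psi_{n,k}$. In the limit,
\begin{equation}\label{e:limI}
\|\Lambda_\infty^mw\|\le C\|Aw\|,\qquad w\in P_+\cH^\infty .
\end{equation}
Put $w_J=P_+\sum_{|l|\le J}u^{(l)}$. By \eqref{e:shift},
\[
\|\Lambda_\infty^mw_J\|^2\ge c(2J-1)\|P_+u^{(0)}\|^2 .
\]
On the other hand, \eqref{e:folland} and duality give $\|\varphi_j(\Lambda_\infty)Au^{(l)}\|\le C2^{-|j-l|}$. Equation \eqref{e:plus}, with $\Delta^m$ in place of $D$, gives $\sum_l\varphi_j(\Lambda_\infty)P_+Au^{(l)}=0$. So we may estimate $\varphi_j(\Lambda_\infty)Aw_J$ by the terms with $|l|>J$ when $|j|\le J$, and by those with $|l|\le J$ otherwise. Thus
\[
\|\varphi_j(\Lambda_\infty)Aw_J\|\le C2^{-|\,|j|-J\,|}.
\]
Since $Aw_J$ is orthogonal to $\ker\Lambda_\infty$, the norm $\|Aw_J\|$ is bounded independently of $J$. Letting $J\to\infty$ in \eqref{e:limI}, we get $P_+u^{(0)}=0$.

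\subsection{Near the boundary}
Write $P\cH=\cH_0\oplus\dots\oplus\cH_\kappa$ as follows. The space $\cH_0$ consists of the vectors fixed by $N$. For $d\ge1$, the space $\cH_d$ consists of the vectors which are fixed by $\exp\fn_{d+1}$ and orthogonal to all vectors fixed by $\exp\fn_d$. Each summand is invariant under $\rho$, $\chi(s)$, $S$ and the coefficients. Let $P_d$ be the projection onto $\cH_d$.

\subsubsection*{The summands with $d\ge1$}
Let $Z=-\sum b_i^2$, summed over the $b_i\in\fn$ of degree $d$. On $\cH_d$ this operator is nonnegative and injective, and it commutes with $\rho$, $s$ and the coefficients. Let $Q\le P_d$ be its spectral projection for the interval $[1,4^d)$. By \eqref{e:cov}, $S^{-l}ZS^l=4^{dl}Z$. So the projections $S^{-l}QS^l$ are mutually orthogonal, with sum $P_d$. Together with \eqref{e:shift} this gives the central identity of the proof:
\begin{equation}\label{e:transport}
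\sum_{l\in\Z}2^{2lm}\|Qu^{(l)}\|^2=\sum_{l\in\Z}\|S^{-l}QS^lu^{(0)}\|^2=\|P_du^{(0)}\|^2<\infty .
\end{equation}
By \eqref{e:folland}, $\Lambda_\infty$ is bounded below on $Q\cH$. Hence
\[
w=\sum_lQu^{(l)}
\]
converges in the domain of $\Lambda_\infty^m$.

The operator $Z^m$ maps $Q\cH^\infty$ bijectively onto itself. Use it in place of $D$ in Lemma \ref{l:equations}. We find
\begin{equation}\label{e:w}
Aw=0\ \text{ for }s>0,\qquad \Delta^mw=0\ \text{ for }s<0,\qquad (B_\nu w)(0)=0 .
\end{equation}

The projection $Q$ acts on $\cK$. Choose a separable invariant subspace of $Q\cK$ in which $w$ takes its values. Decompose it into a direct integral of irreducible representations $(x_z,\pi_z)$ of $C(\Sigma)\otimes C^*(N)$ \cite[\S8]{Dix}. Almost all of them are nontrivial and weakly contained in $\cK$, so they lie in $\Gamma'$ by Lemma \ref{l:boundary}. The operators $X_I$, the coefficients and the traces decompose accordingly. Thus almost every component $w_z$ lies in $H^m_{\pi_z}$ and solves the model problem at $(x_z,\pi_z)$. By hypothesis, $w=0$ for $s>0$.

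By \eqref{e:hardy} we may now test the second equation of \eqref{e:w} against $w$ itself. This gives $\Lambda_\infty^mw=0$, and so $w=0$. Then $Qu^{(l)}=\varphi_l(\Lambda_\infty)w=0$ for all $l$, and \eqref{e:transport} shows that $P_du^{(0)}=0$.

\subsubsection*{The summand $\cH_0$}
Here $\cH_0=L^2(\R;\cK_0)$, $\Lambda_\infty=|\partial_s|$ and $A=a_0\partial_s^m$, and $a_0$ has a left inverse over $C(\Sigma)$. For $e\in\cK_0$ consider the tempered distribution
\[
\Phi=\sum_l\scalar{\partial_s^{2m}P_0u^{(l)}}{e}_{\cK_0} .
\]
By \eqref{e:plus} with $D=e_0^m$, and by \eqref{e:minus}, it is supported at $s=0$. So $\widehat\Phi$ is a polynomial. By \eqref{e:shift},
\[
\int_{2^l\le|\sigma|\le2^{l+1}}|\widehat\Phi(\sigma)|^2\,d\sigma\le C2^{2lm}\qquad\text{for all }l\in\Z .
\]
Letting $l\to+\infty$ shows that all terms of $\widehat\Phi$ have degree at most $m-\frac12$. Letting $l\to-\infty$ shows that they have degree at least $m-\frac12$. Hence $\Phi=0$, and $P_0u^{(0)}=0$.

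All components of $u^{(0)}$ have now been shown to vanish. This contradiction proves Proposition \ref{p:core}. \qed

\section{Proof of the main result}\label{s:proof}

\subsection{The implications (a) $\Rightarrow$ (b) and (c) $\Rightarrow$ (a)}
Since \eqref{e:I} is a special case of \eqref{e:E}, the first implication is Proposition \ref{p:transplant}(b).

Assume (c). Given an element of $H^m(M)$, let $u\in H^m$ be its extension of least norm. It is orthogonal to all elements of $H^m$ which vanish on $M$, so $\Lambda^{2m}u=0$ on $\{t<0\}$. Proposition \ref{p:core} gives \eqref{e:E}, with $\|u\|_{m-1}$ as the last term. The extensions of least norm form a closed subspace of $H^m$ on which restriction to $M$ is injective. As $H^m\subset H^{m-1}$ is compact, on this subspace
\[
\|u\|_{m-1}\le\eta\|u\|_m+C_\eta\|u\|_{L^2(M)}\qquad\text{for every }\eta>0 .
\]
This proves (a).

\subsection{The implication (b) $\Rightarrow$ (c)}
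We work in the model setting. For a subspace $E$ of the enveloping algebra $\cU(\fn)$, call $u\in H^k$ \emph{$E$-regular} if $Du\in H^k$ for all $D\in E$. For the data $F,F_I,v_\nu$ of \eqref{e:transm}, this refers to the norms in \eqref{e:core}.

\begin{lemma}\label{l:tangential}
Suppose that \eqref{e:core} holds in the model setting. If $u\in H^m$ solves \eqref{e:transm} with $\cU(\fn_d)$-regular data, then $u$ is $\cU(\fn_d)$-regular in $H^m$.
\end{lemma}

\begin{proof}
We use downward induction on $d$; the case $d=\kappa+1$ is trivial. Put
\[
E_0=\cU(\fn_{d+1}),\qquad E_{p+1}=E_p+E_p\fn_d .
\]
We show by induction on $p$ that $E_p$-regular data give an $E_p$-regular solution. The case $p=0$ is the hypothesis of the outer induction.

Let the data be $E_{p+1}$-regular. Then $u$ is already $E_p$-regular. Let $Y\in\fn_d$. Since $[Y,\fg]$ lies in the ideal $\fn_{d+1}$,
\begin{equation}\label{e:comm}
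X_Ie^{hY}=e^{hY}\Bigl(X_I+h\sum_{|J|<|I|}X_JD_{IJ}(h)\Bigr),
\end{equation}
where the $D_{IJ}$ are polynomials in $h$ with values in $E_0$. In particular, if $w$ is $E_0$-regular in $H^k$, $k\ge0$, then $e^{hY}w$ is bounded in $H^k$ for $|h|\le1$.

The operators $e^{hY}$ act pointwise in $t$. Hence $u_h=h^{-1}(e^{hY}-1)u\in H^m$ solves equations of the form \eqref{e:transm}. By \eqref{e:comm} its data are made up of the difference quotients of the original data and of terms $e^{hY}X_JDu$ and $e^{hY}DF_I$ with $D\in E_0$. In the equation on $\{t<0\}$ we keep up to $m$ factors $X_j$ on the left. All these data are bounded as $h\to0$.

Moreover $u_h=Y\int_0^1e^{\theta hY}u\,d\theta$ is bounded in $H^{-\kappa}$, and
\[
\|u_h\|_{m-1}\le\eta\|u_h\|_m+C_\eta\|u_h\|_{-\kappa}.
\]
By \eqref{e:core}, $u_h$ is bounded in $H^m$, so $Yu\in H^m$. Differentiating \eqref{e:comm} at $h=0$, we see that $Yu$ solves \eqref{e:transm} with $E_p$-regular data. Thus $Yu$ is $E_p$-regular, and $u$ is $E_{p+1}$-regular.
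\end{proof}

Assume (b), and suppose that (c) fails. Among the pairs in $\Gamma$ with a nonzero solution $v$ of finite energy, choose $(x,\pi)$ of least depth. Then Proposition \ref{p:core} applies in the model setting. Let $u\in H^m_\pi$ be the extension of $v$ of least norm. It solves \eqref{e:transm} with zero data, so it is $\cU(\fn)$-regular by Lemma \ref{l:tangential}. Since $a_0(x)$ is injective, the equation expresses $\partial_t^mv$ through the $\partial_t^jv$, $j<m$, with coefficients in $\cU(\fn)$. Hence $Dv\in L^2(\R_+;V_\pi)$ for all $D\in\cU(\fg)$.

It remains to prove decay. Let $\zeta(t)$ be a cut-off which vanishes for $t\le\frac12$ and equals $1$ for $t\ge1$. Let $\theta(t)$ be a bounded smooth function which equals $\delta t$ on $[0,1]$, and whose derivatives of orders $1,\dots,m$ are $O(\delta)$. Apply Proposition \ref{p:transplant}(a) to $w=e^\theta\zeta v$. The commutator of $A_{x,\pi}$ with $e^\theta$ contributes at most $C\delta\|w\|_m$, which is absorbed for small $\delta$. So $\|w\|_m$ is bounded independently of $\theta$. Letting $\theta$ increase to $\delta t$, we obtain $e^{\delta t}v\in L^2$.

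By interpolation, all $Dv$ decay exponentially. Each $d\pi(Y)$, $Y\in\fn$, is a combination of the induced operators with polynomial coefficients in $t$. Therefore $v$ is rapidly decreasing, contrary to (b). The three conditions of Theorem \ref{t:main} are thus equivalent.

\begin{cor}[cf.\ \cite{Nhi,Str25}]\label{c:intrinsic}
For $k\ge1$ the norm of $H^k(M)$ is equivalent to $\sum_{|I|\le k}\|X_Iu\|_{L^2(M)}$.
\end{cor}

\begin{proof}
The system $A=(X_I)_{|I|=k}$, with no boundary condition, satisfies (b).
\end{proof}

\subsection{Regularity}
The last assertions of Theorem \ref{t:main} follow from \eqref{e:E} by the commutator method of \cite{KN}. We give the argument in the collar. In the interior it is the same, with mollifiers in all variables. After a cut-off we may therefore assume that $u$ is supported in the collar.

Let $|u|_{k,\sigma}$ be the sum of the norms of $X_Iu$, $|I|\le k$, in $L^2(dt;W^\sigma(\Sigma))$, where $W^\sigma$ is the ordinary Sobolev space. Since $a_0$ is injective, partial hypoellipticity \cite[Theorem B.2.9]{Hor} shows that $|u|_{m,\sigma}<\infty$ for sufficiently negative $\sigma$. This also defines the traces $\gamma B_\nu u$. Write $\gamma B_\nu u=\gamma v_\nu$ with $v_\nu\in H^{m-m_\nu}(M)$.

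Let $R_\delta$ be smoothing operators on $\Sigma$ which are bounded as pseudodifferential operators of order $\sigma$ and converge to an elliptic operator of that order. Iterated commutators of $R_\delta$ with the $X_j$ again have order $\sigma$. Commutators with functions have order $\sigma-1$. Apply \eqref{e:E} to $R_\delta u$ and use Corollary \ref{c:intrinsic}. Letting $\delta\to0$ we get
\[
|u|_{m,\sigma}\le C\Bigl(|Au|_{0,\sigma}+\sum_\nu|v_\nu|_{m-m_\nu,\sigma}+|u|_{m-1,\sigma}+|u|_{m,\sigma-1}\Bigr),
\]
in the sense that the left side is finite whenever the right side is. The embedding of $H^1(M)$ in the Sobolev space of order $1/\kappa$ gives, in the same way,
\[
|u|_{m-1,\sigma}\le C|u|_{m,\sigma-1/\kappa}.
\]
So $\sigma$ can be raised in steps of $1/\kappa$ as far as the data allow. At $\sigma=0$ the functions $R_\delta u$ are bounded in $H^m(M)$, whence $u\in H^m(M)$. For smooth data every $\sigma$ is reached, and the equation supplies the derivatives in $t$. This completes the proof of Theorem \ref{t:main}. \qed

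\section{The Calder\'on projection}\label{s:calderon}

In this section $A$ is a square system of order $m$, and both $A$ and $A^t$ are maximally hypoelliptic near $M$. That is, they satisfy \eqref{e:I} for functions supported in a neighbourhood of $M$. It is known that then
\begin{equation}\label{e:higher}
\|u\|_{m+k}\le C_k\bigl(\|Au\|_k+\|u\|\bigr),\qquad k\ge0,
\end{equation}
for smooth $u$ supported in $M$, and likewise for $A^t$ \cite{AMY}, \cite[Chapter 8]{Str23}.

By \eqref{e:I}, the minimal realization $A_{\min}$ has domain $H_0^m(M)$ and closed range. Its kernel $Z(A)$, the space of \emph{inner solutions}, is finite-dimensional. Put $\vec\gamma u=(\gamma X_0^ju)_{j<m}$. If $u\in H^m(M)$ and $\vec\gamma u=0$, then the extension of $u$ by zero lies in $H^m$. So $\ker\vec\gamma=H_0^m(M)$ by \eqref{e:hardy}. The space of Cauchy data is
\[
\mathbf B=\vec\gamma H^m(M)\cong H^m(M)/H^m_0(M).
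\]

\subsection{The invertible double}
We use the square of the double $\left(\begin{smallmatrix}0&A^t\\A&0\end{smallmatrix}\right)$, with Dirichlet conditions.

\begin{prop}\label{p:double}
The operators $AA^t$ and $A^tA$, with the boundary condition $\vec\gamma u=0$, satisfy the conditions of Theorem \ref{t:main} in order $2m$.
\end{prop}

\begin{proof}
By \eqref{e:higher}, both operators satisfy \eqref{e:I}. Let $v$ be a rapidly decreasing solution of $A_{x,\pi}A^t_{x,\pi}v=0$ with $\partial_t^jv(0)=0$ for $j<m$. Integration by parts gives $A^t_{x,\pi}v=0$. Extend $v$ by zero and apply Proposition \ref{p:transplant}(a) to $A^t$. This gives $v=0$. The other operator is treated in the same way.
\end{proof}

Let $(AA^t)_D^{-1}$ be the inverse of the variational Dirichlet realization on $Z(A^t)^\perp$, extended by zero. By Theorem \ref{t:main} it maps $L^2(M)$ boundedly to $H^{2m}(M)$ and preserves smoothness. Inner solutions are smooth for the same reason. Put
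\[
G_{\max}=A^t(AA^t)_D^{-1},\qquad G_{\min}=(A^tA)_D^{-1}A^t,
\]
the second in the variational sense. These are the Moore--Penrose inverses of $A_{\max}=(A^t_{\min})^*$ and of $A_{\min}$. They map $L^2(M)$ to $H^m(M)$ and to $H_0^m(M)$ respectively, and they preserve smoothness.

\begin{dfn}
Put
\[
R=G_{\max}+G_{\min}-G_{\max}AG_{\min},\qquad K=1-RA .
\]
The \emph{Calder\'on projection} is given by $C_+\vec\gamma u=\vec\gamma Ku$, for $u\in H^m(M)$. The realization $A_{C_+}$ is the restriction of $A_{\max}$ to those $u$ with $Ku\in H_0^m(M)$.
\end{dfn}

The construction involves only $A$ and the $L^2$ structure on $M$. As an abstract device, $R$ is in the spirit of Vishik's solvable extensions \cite{Vis}. What Theorem \ref{t:main} adds is that $R$ gains the full $m$ derivatives up to the boundary.

\begin{theorem}\label{t:calderon}
\textup{(a)} $C_+$ is a well-defined bounded projection of $\mathbf B$ onto $\vec\gamma(\ker A\cap H^m(M))$. It maps smooth data to smooth data.

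\textup{(b)} The domain of $A_{C_+}$ lies in $H^m(M)$ and equals $\{u\in H^m(M)\mid C_+\vec\gamma u=0\}$. The operator $A_{C_+}$ is Fredholm, with kernel $Z(A)$ and range $Z(A^t)^\perp$.

\textup{(c)} If $A=A^t$, then $\im C_+$ and $\ker C_+$ are complementary Lagrangian subspaces of $\mathbf B$ for the Green form $\scalar{Au}{v}-\scalar{u}{Av}$. Moreover $A_{C_+}$ is selfadjoint, with compact resolvent.

\textup{(d)} Fix the fields $X_j$. On the set of operators with $Z(A)=Z(A^t)=0$, the map $A\mapsto C_+$ is locally Lipschitz from the $C^{2m}$ norm of the coefficients to the operator norm on $\mathbf B$.
\end{theorem}

\begin{proof}
Let $\Pi$ and $\Pi^t$ be the orthogonal projections onto $Z(A)$ and $Z(A^t)$. The range of $A_{\max}$ is $Z(A^t)^\perp$. The Moore--Penrose identities give
\begin{equation}\label{e:R}
AR=1-\Pi^t,\qquad R\Pi^t=0,\qquad RAu=u-\Pi u\quad\text{for }u\in H_0^m(M).
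\end{equation}

(a) By \eqref{e:R} we have $AK=0$ and $KH_0^m(M)=Z(A)$. Also $K$ is the identity on $\ker A$. Finally, $K$ is bounded on $H^m(M)$ and preserves smoothness.

(b) By \eqref{e:R}, $KR=0$. If $Ku\in H_0^m(M)$, then $Ku\in Z(A)$ and $u=RAu+Ku$. So the domain of $A_{C_+}$ is $\im R+Z(A)\subset H^m(M)$. The kernel and range are read off from \eqref{e:R}.

(c) Now $G_{\max}^*=G_{\min}$. The operators $G_{\max}A$ and $AG_{\min}$ both act as the orthogonal projection $\Theta$ onto $(\ker A_{\max})^\perp$. Hence
\[
G_{\max}AG_{\min}=\Theta G_{\min}=G_{\max}\Theta
\]
is selfadjoint, and so is $R$. It is compact, with kernel $Z(A)$. With respect to $Z(A)^\perp\oplus Z(A)$ we have $A_{C_+}=R^{-1}\oplus0$, which is selfadjoint with compact resolvent. In particular $\ker C_+$ is isotropic, and $\im C_+$ clearly is. The Green form is nondegenerate on $\mathbf B$ because $a_0$ is invertible on $\Sigma$. Complementary isotropic subspaces of a symplectic space are Lagrangian, cf.\ \cite[Section 6.2]{BLZ}.

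(d) The maps
\[
AA^t:H^{2m}(M)\cap H_0^m(M)\longrightarrow L^2(M),\qquad A^tA:H_0^m(M)\longrightarrow H_0^m(M)^*
\]
are isomorphisms between spaces which do not depend on $A$. By Corollary \ref{c:intrinsic}, they and the remaining factors of $K$ are locally Lipschitz functions of the coefficients. Inversion is locally Lipschitz as well.
\end{proof}

\begin{remark}
\textup{(1)} Part (c) extends the Lagrangian property and the existence of a selfadjoint Fredholm extension, which are parts (I) and (V) of the General Cobordism Theorem in \cite{BLZ}. The parts of that theorem which refer to the spectrum of the tangential operator need not be meaningful in the present setting.

\textup{(2)} For $m=1$, Theorem \ref{t:main} also covers the double of \cite{BLZ} itself. This is $A\oplus(-A^t)$ with the condition $\gamma f_-=T\gamma f_+$, where $a_0^*T>0$. For a rapidly decreasing model solution, Green's formula gives $\scalar{a_0f_+(0)}{Tf_+(0)}=0$. So $f_\pm(0)=0$, and $f_\pm=0$ by Proposition \ref{p:transplant}(a).
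\end{remark}

\end{document}
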